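\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}

\begin{document}

\title[Strange attractors in the Lorenz equations]
{Strange attractors in the Lorenz equations without computer assistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

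\subjclass[2020]{Primary: 37D45; Secondary: 37C40, 37G25, 34E15.}
\keywords{Lorenz equations, strange attractor, SRB measure, homoclinic
tangency, infinitesimal Lyapunov function.}

\begin{abstract}
We prove, without computer assistance, that the Lorenz equations with
positive parameters $\sigma,r,b$ have strange attractors. Let $r_H$ be
the threshold of instability of steady convection, keep $\sigma>1$ away
from $1$, and fix any interval of values of $r/r_H$ above $1$. For all
small $b/\sigma$, a definite proportion of this interval consists of
parameters with a physical SRB measure. The interval also contains
parameters with infinitely many stable periodic orbits. This covers
$b=8/3$ with all large $\sigma$, and $\sigma=10$, $r$ near $28$, with
all small $b$.

The proof shows that a Poincar\'e map converges, with all its
derivatives, to the family
$(w,y)\mapsto(a+\kappa w+c\log\sin w+y,\,0)$.
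\end{abstract}

\maketitle

\section{Introduction}

In 1963 Lorenz \cite{Lo} studied the model of thermal convection
\begin{align}\label{eq:lorenz}
 \dot X=\sigma(Y-X),\qquad \dot Y=rX-Y-XZ,\qquad \dot Z=XY-bZ,
\end{align}
where $\sigma,r,b>0$. He noted that, if $\sigma>b+1$, all equilibria
are unstable once $r$ exceeds
\begin{align*}
 r_H=r_H(\sigma,b)=\frac{\sigma(\sigma+b+3)}{\sigma-b-1}.
\end{align*}
Past this threshold, at $(\sigma,r,b)=(10,28,8/3)$, his numerical
solutions were nonperiodic and sensitive to initial conditions. The
attempt to explain this observation produced the geometric Lorenz
attractors \cite{ABS,GW} and later the theory of singular hyperbolicity
\cite{MPP,APPV}.

It is much harder to prove that the equations \eqref{eq:lorenz}
themselves behave in this way. Tucker \cite{Tu} did so near the
classical parameters, solving the fourteenth problem of Smale
\cite{Sm}, by an argument that rests on a large rigorous computation.
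The dependence on a computer and on particular parameter values is one
of the motivations of Araujo and Salgado \cite{AS}. They characterize
partial and sectional hyperbolicity by infinitesimal Lyapunov functions,
with the aim of detecting such structures from the vector field alone.

Analytic proofs of the existence of Lorenz attractors are available for
other equations: the cubic systems of Rychlik \cite{Ry} and Robinson
\cite{Ro89}, and the extended Lorenz model of Ovsyannikov and Turaev
\cite{OT}, which is a larger family than \eqref{eq:lorenz} with positive
parameters. For \eqref{eq:lorenz}, Hastings and Troy \cite{HT} proved
the existence of a homoclinic loop, and Chen \cite{Ch} obtained
multi-round loops and chaotic trajectories by analytic means. Such
results do not decide whether chaotic motion occurs for a set of initial
conditions of positive volume. Moreover, numerical work shows that
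singular hyperbolicity is soon lost when the parameters move away from
the classical ones, because the return map develops folds; see Sparrow
\cite{Sp}. Luzzatto and Viana \cite{LV} proved that chaos persists, in
the sense of measure, in a one-dimensional model of this situation.

We prove that \eqref{eq:lorenz} has strange attractors and physical SRB
measures for a set of $r$ of positive measure, in any prescribed range
above Lorenz's threshold, as soon as $b/\sigma$ is small. To our
knowledge this is the first proof without computer assistance that the
Lorenz equations with positive parameters have a strange attractor. We
also show that they can have infinitely many stable periodic orbits.

The regime we use was analyzed by formal asymptotic methods by Fowler
and McGuinness \cite{FM}, for large $\sigma$ and $r$ comparable to
$\sigma$; see also \cite{Sp} for small $b$. The picture of short bursts
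separated by long passages near the $Z$-axis, and of a return map with
many cusps, is theirs. We justify this picture with control of all
derivatives. We also show that it yields recurrent motion in the whole
range $r>r_H$, and we verify the nondegeneracy conditions that allow us
to apply the theory of H\'enon-like maps \cite{BC,MV,BY,WY,Be}.

Two limitations should be stated. The attractors we find are of H\'enon
type: they do not contain the origin and are not the robust attractor of
\cite{Tu}. Also, our bound on $b/\sigma$ is not explicit, so nothing is
claimed for the triple $(10,28,8/3)$.

\subsection{Preliminary definitions}

The system \eqref{eq:lorenz} contracts volume and has a bounded trapping
region which all orbits enter. The maximal invariant subset of this
region is the \emph{global attractor}.

\begin{definition}
Following \cite{MV}, a \emph{strange attractor} is a compact invariant
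set whose basin of attraction has non-empty interior, and which contains
a dense forward orbit along which some tangent vector grows
exponentially.
\end{definition}

\begin{definition}
An \emph{SRB measure} is an ergodic invariant probability measure with a
positive Lyapunov exponent whose conditional measures on unstable
manifolds are absolutely continuous. An invariant probability measure is
\emph{physical} if it is the weak limit of the forward time averages of
a set of points of positive volume.
\end{definition}

An SRB measure has positive entropy. If its exponents transverse to the
flow are non-zero, then it is physical \cite{PS}. This is automatic for
a three-dimensional flow that contracts volume.

We recall from \cite{AS} that a flow is \emph{strictly $\cJ$-separated},
for a field $\cJ$ of non-degenerate indefinite quadratic forms, if its
derivative at positive times sends each non-zero vector with $\cJ\ge0$
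to a vector with $\cJ>0$. On a trapping region this implies a dominated
splitting over the maximal invariant subset \cite[Theorem 2.13]{AS}.

\subsection{Statement of the results}

Our main result is the following.

\begin{maintheorem}\label{thm:A}
Let $\sigma_0>1$ and let $J\subset(1,\infty)$ be a non-empty open
interval. There are $\eps_0,m_0>0$ such that, whenever
\begin{align}\label{eq:regime}
 \sigma\ge\sigma_0\quad\text{and}\quad 0<b\le\eps_0\sigma,
\end{align}
the interval $J$ contains a set of Lebesgue measure at least $m_0$ of
values of $r/r_H$ for which the Lorenz equations have a physical SRB
measure. It also contains a set of measure at least $m_0$ for which they
have a stable periodic orbit.
\end{maintheorem}

The constant $m_0$ does not depend on $\sigma$ or $b$. On the
topological side we have the next result.

\begin{maintheorem}\label{thm:B}
The number $\eps_0$ can be chosen so that, under \eqref{eq:regime}, the
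interval $J$ also contains
\begin{enumerate}
\item a set of positive Lebesgue measure of values of $r/r_H$ for which
the Lorenz equations have a strange attractor carrying a physical SRB
measure;
\item an interval $J'$ in which the parameters with a homoclinic
tangency of a periodic orbit are dense, and those with infinitely many
stable periodic orbits are residual.
\end{enumerate}
\end{maintheorem}

In particular, the global attractor is out of reach of invariant cone
fields for these parameters.

\begin{maincorollary}\label{cor:C}
For $r/r_H\in J'$ the global attractor has no dominated splitting. Hence
there is no field $\cJ$ for which the flow is strictly $\cJ$-separated
on a trapping region containing it.
\end{maincorollary}

\subsubsection{The limit of the return map}

Multiply time by $\sigma+1$ and define $x,q$ by
\[
 X=\sqrt2\,(\sigma+1)x,\qquad \sigma(Z-r+1)=(\sigma+1)^2(q+x^2).
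\]
In the global coordinates $(x,\dot x,q)$, the system \eqref{eq:lorenz}
becomes
\begin{align}\label{eq:sys}
 \ddot x+\dot x+(q+x^2)x=0,\qquad \dot q=\beta x^2-\eps(q+\rho),
\end{align}
where
\begin{align}\label{eq:param}
 \eps=\frac{b}{\sigma+1},\qquad \beta=\frac{2\sigma-b}{\sigma+1},
 \qquad \rho=\frac{\sigma(r-1)}{(\sigma+1)^2}.
\end{align}
The threshold $r_H$ corresponds to
$\rho_H=(\beta+\eps)(1+\eps)/(2\beta-2)$. The results above are
consequences of the following description of \eqref{eq:sys}.

\begin{maintheorem}\label{thm:D}
Let $1<\beta_0\le2$. For all but countably many
$\rho_0>\beta_0/(2\beta_0-2)$ there are real constants $\kappa$, $c>0$,
$d\ne0$ and $\ell>0$ with the following property. To each
$(\eps,\beta,\rho_*)$ near $(0,\beta_0,\rho_0)$, with $\eps>0$, one can
associate a change of parameter
\[
 \rho=\rho_*+\eps\,\frac{a-a_0}{d},\qquad
 a_0=a_0(\eps,\beta,\rho_*)\ \text{bounded},
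\]
and a cross-section of \eqref{eq:sys} with analytic coordinates $(w,y)$
depending analytically on $a$. On any compact box of points
$(w,y,a)\in(0,\pi)\times\RR\times\RR$, a Poincar\'e map $F_a(w,y)$ is
defined when $(\eps,\beta,\rho_*)$ is close enough to
$(0,\beta_0,\rho_0)$. It is an analytic family of embeddings and, as
$(\eps,\beta,\rho_*)\to(0,\beta_0,\rho_0)$,
\begin{align}\label{eq:limit}
 F_a(w,y)\longrightarrow H_a(w,y):=(a+\kappa w+c\log\sin w+y,\ 0)
\end{align}
uniformly on the box, with all derivatives in $(w,y,a)$. The return time
multiplied by $\eps$ converges uniformly to $\ell$.
\end{maintheorem}

\subsection{Examples}

\begin{example}
Keep Lorenz's value $b=8/3$. Then $r_H/\sigma\to1$ as $\sigma\to\infty$.
Given $1<s_1<s_2$, for every large $\sigma$ there is a physical SRB
measure for a definite proportion of the $r\in(s_1\sigma,s_2\sigma)$.
The same holds for $b=1$, the case of the Malkus waterwheel.
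\end{example}

\begin{example}
Keep Lorenz's value $\sigma=10$. Then $r_H\to130/9<28$ as $b\to0$. For
every small $b$, the interval $27.9<r<28.1$ contains a set of positive
measure of parameters with a strange attractor, and also parameters with
infinitely many stable periodic orbits.
\end{example}

\subsection{Organization of the text}

In Section~\ref{sec:limit} we study \eqref{eq:sys} with $\eps=0$ and
find bursts which reproduce themselves after a slow passage along the
axis. We compute the return map near such a burst, and prove
Theorem~\ref{thm:D}, in Section~\ref{sec:return}. In
Section~\ref{sec:attr} we analyze the limit family and prove
Theorems~\ref{thm:A} and~\ref{thm:B} and Corollary~\ref{cor:C}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some properties of the limit system}\label{sec:limit}

In this section we fix $1<\beta\le2$ and set
\[
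 \theta=\frac{2-\beta}{\beta}\in[0,1),\qquad p_0=\frac14+\frac\theta{19}.
\]
Note that $\beta/(2\beta-2)=1/(1-\theta)$. We write $u=(x,\dot x)$.

\subsection{Bursts}

For $\eps=0$ the axis $u=0$ consists of equilibria. The transverse
eigenvalues at height $q$ are the roots of $\lambda^2+\lambda+q=0$.
They are non-real for $q>1/4$, and their largest real part is
\[
 \Lambda(q)=-\tfrac12+\sqrt{\max\{\tfrac14-q,0\}},
\]
which has the sign of $-q$. For $p>0$ the equilibrium at height $-p$ has
a one-dimensional unstable manifold. We call the branch that leaves with
$x>0$ the \emph{burst} from $-p$.

\begin{lemma}\label{le:G}
The burst from $-p$ converges to an equilibrium at a height $G(p)>-p$,
and
\begin{align}\label{eq:Gbound}
 0\le p-G(p)\le\frac\theta6\,\big(p+G(p)\big)^2 .
\end{align}
On $(p_0,2]$ the function $G$ is larger than $1/4$ and is not constant.
Near each point of this interval it extends holomorphically in
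$(p,\beta)$.
\end{lemma}

\begin{proof}
Consider
\[
 K=\tfrac12(\dot x+x)^2+\tfrac14(q+x^2)^2+\tfrac\theta4q^2,\qquad
 E=\tfrac12\dot x^2+\tfrac12qx^2+\tfrac14x^4 .
\]
For $\eps=0$ we have $\dot K=-\frac12\beta\theta x^4$ and
$\dot E=-\dot x^2+\frac12\beta x^4$. So $\dot x+x$ and $q+x^2$ are
bounded in the future, and hence so are $x$, $\dot x$ and $q$. Since
$\dot q=\beta x^2$, the height $q$ increases to a limit $G>-p$, and
$\int x^2\,dt<\infty$. As $\dot x$ and $\ddot x$ are bounded, it follows
that $u\to0$.

On the axis, $K=q^2/(2\beta)$ and $E=0$. Integration along the whole
burst gives
\begin{align}\label{eq:ident}
 p^2-G^2=\theta\beta^2\int x^4\,dt,\qquad
 \int\dot x^2\,dt=\frac\beta2\int x^4\,dt .
\end{align}
Put $L=p+G>0$ and $\bar q=(G-p)/2$, so that
$\int(q-\bar q)^2x^2\,dt=L^3/(12\beta)$. Integrating by parts,
\[
 \beta\int x^4\,dt=\int x^2\dot q\,dt=-2\int(q-\bar q)x\dot x\,dt
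 \le2\Big(\frac{L^3}{12\beta}\int\dot x^2\,dt\Big)^{1/2}.
\]
(This is a case of the sharp interpolation inequality of Sz.-Nagy.) With
the second identity in \eqref{eq:ident} it yields
$\beta^2\int x^4\,dt\le L^3/6$. The first identity now gives
\eqref{eq:Gbound}.

If $G(p)\le1/4$, then \eqref{eq:Gbound} implies
$p-\frac14-\frac\theta6(p+\frac14)^2\le0$. The left side is strictly
increasing on $[0,2]$. It is non-negative at $p_0$, because
$\frac16(\frac12+\frac1{19})^2<\frac1{19}$. Hence $G>1/4$ on $(p_0,2]$.
For $p=2$ the bound \eqref{eq:Gbound} reads $4\le L+\theta L^2/6$, which
forces $G(2)>1/2$. Since $G(p)\le p<1/2$ near $p_0$, the function $G$ is
not constant.

Finally, the local unstable manifold and its images by the flow in
finite time depend holomorphically on $(p,\beta)$. Complex solutions
that start near the equilibrium at height $G>1/4$ stay near it and
satisfy $|u(t)|\le Ce^{-t/3}$, because the transverse eigenvalues have
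real part $-1/2$ and $|\dot q|\le C|u|^2$. So $q(t)$ converges uniformly
for nearby complex $(p,\beta)$, and its limit is holomorphic.
\end{proof}

\subsection{Balance of contraction and expansion}

For $\eps>0$ the axis is still invariant, and on it
$\dot q=-\eps(q+\rho)$. An orbit that lands near the axis drifts
downwards. It is attracted to the axis while $q>0$ and repelled
afterwards. Write
\[
 \omega(q)=\sqrt{q-\tfrac14}\quad(q\ge\tfrac14),\qquad
 k(q)=\sqrt{\tfrac14-q}\quad(q\le\tfrac14).
\]
For $-\rho<q_2<0$ and $q_1>1/4$ we define the analytic functions
\begin{gather}
 \Omega(q_1,\rho)=\int_{1/4}^{q_1}\frac{\omega(q)}{q+\rho}\,dq,\qquad
 S(q_2,\rho)=\int_{q_2}^{1/4}\frac{k(q)}{q+\rho}\,dq,\nonumber\\
 I(q_2,q_1,\rho)=\int_{q_2}^{q_1}\frac{\Lambda(q)}{q+\rho}\,dq
 =S(q_2,\rho)-\frac12\log\frac{q_1+\rho}{q_2+\rho}.\label{eq:I}
\end{gather}
To leading order, $\Omega/\eps$ is the angle of rotation during the
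descent from $q_1$ to $q_2$, and $I/\eps$ is the logarithmic growth of
$|u|$. So we look for $p$ with $I(-p,G(p),\rho)=0$. It is essential that
$G(p)>1/4$, since rotation is what creates the folds. The next
inequality guarantees this down to Lorenz's threshold.

\begin{lemma}\label{le:ineq}
With $\mu=1-\theta$ we have
$\displaystyle\int_{-p_0}^{1/4}\frac{\Lambda(q)}{1+\mu q}\,dq<0$.
\end{lemma}

\begin{proof}
For $0\le s\le1/4$ put $A=\Lambda(-s)$ and $D=-\Lambda(s)$. Then
$A+A^2=s=D-D^2$. So $D-A=A^2+D^2\ge0$ and $s(A+D)=(D-A)-(D^3-A^3)$.
Therefore
\[
 \frac{D}{1+\mu s}-\frac{A}{1-\mu s}
 =\frac{\theta(D-A)+\mu(D^3-A^3)}{1-\mu^2s^2}
 \ge\theta(D-A)+\mu(D^3-A^3).
\]
With $A_1=\Lambda(-\frac14)=(\sqrt2-1)/2$, we have
\begin{align*}
 \int_0^{1/4}(D-A)\,ds&=\frac14-\frac{\sqrt2}6>0.01429,\\
 \int_0^{1/4}(D^3-A^3)\,ds&=\frac1{320}-\frac{A_1^4}4-\frac{2A_1^5}5
 >0.0025 .
\end{align*}
So the interval $[-\frac14,\frac14]$ contributes at most
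$-0.01429\,\theta-0.0025\,\mu$ to the integral in the statement. Since
$p_0<0.303$ and $\Lambda(-0.303)<0.244$, the interval $[-p_0,-\frac14]$
contributes at most
\[
 \frac\theta{19}\cdot\frac{0.244}{1-0.303\,\mu}
 \le0.01285\,\theta+0.0056\,\theta\mu\le0.01285\,\theta+0.0014 .
\]
The sum is at most $-0.00144(\theta+\mu)+0.0014<0$.
\end{proof}

\subsection{Nondegenerate balanced bursts}

Suppose that $I(-p,G(p),\rho_0)=0$. Denote by $I_\rho$ and $\Omega_\rho$
the derivatives in $\rho$ at $(-p,G(p),\rho_0)$ and at $(G(p),\rho_0)$.
Set $\omega_0=\omega(G(p))$ and
\begin{align}\label{eq:const}
 h=\frac{\rho_0-p}{\Lambda(-p)},\qquad
 \kappa=\frac{h\,G'(p)}{2(G(p)+\rho_0)},\qquad
 d=2\omega_0\kappa I_\rho-(1-\kappa)\Omega_\rho .
\end{align}
By \eqref{eq:I}, at this point
\begin{align}\label{eq:dI}
 \frac{\partial I}{\partial q_2}=-\frac1h,\qquad
 \frac{d}{dp}I(-p,G(p),\rho_0)=\frac{1-\kappa}h .
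\end{align}

\begin{proposition}\label{pr:regular}
For all but countably many $\rho_0>1/(1-\theta)$ there is $p$ with
$p_0<p<\min\{2,\rho_0\}$ such that
\[
 I(-p,G(p),\rho_0)=0,\qquad \kappa\notin\{0,1\},\qquad d\ne0 .
\]
\end{proposition}

\begin{proof}
For $p\in(p_0,2]$ and $0\le\mu<1/p$ let
\[
 B(p,\mu)=\int_{-p}^{G(p)}\frac{\Lambda(q)}{1+\mu q}\,dq,
\]
so that $B(p,1/\rho)=\rho\, I(-p,G(p),\rho)$. Since $q\Lambda(q)<0$ for
$q\neq0$, we have $\partial_\mu B>0$. Moreover $B\to+\infty$ as
$\mu p\to1$, and
\[
 B(2,0)=\tfrac94-\tfrac12\big(2+G(2)\big)\ge\tfrac14 .
\]
Let $P=\{p\in(p_0,2):B(p,0)<0\}$. For $p\in P$ there is a unique
$\rho(p)\in(p,\infty)$ with $B(p,1/\rho(p))=0$. At this point
$I_\rho\neq0$, so $\rho(\cdot)$ is analytic on $P$.

Every $\rho_0>1/(1-\theta)$ is a value of $\rho(\cdot)$. Indeed,
$B(p,1/\rho_0)<0$ for $p$ near $p_0$, by Lemma~\ref{le:ineq}, the
inequality $G>1/4$ and monotonicity in $\mu$. On the other hand,
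$B(p,1/\rho_0)>0$ for $p$ near $\min\{2,\rho_0\}$. A zero in between
belongs to $P$, again by monotonicity in $\mu$.

Put $N(p)=\Omega(G(p),\rho(p))>0$. The right endpoint $\bar p$ of any
component of $P$ satisfies $\bar p<2$ and $B(\bar p,0)=0$. Since
$B(\bar p,\mu)>0$ for $\mu>0$, we get $\rho(p)\to\infty$, and so
$N(p)\to0$, as $p\nearrow\bar p$. Thus neither $\rho$ nor $N$ is
constant on any component of $P$, and the same is true of $G$ by
Lemma~\ref{le:G}. By analyticity, $G'\rho'N'$ has only countably many
zeros in $P$. We discard their images under $\rho(\cdot)$.

For any remaining $\rho_0=\rho(p)$ we have $\kappa\ne0$, because
$G'(p)\neq0$. By \eqref{eq:dI},
\[
 \rho'(p)=\frac{\kappa-1}{hI_\rho},\qquad
 N'(p)=\frac{2\omega_0\kappa}h+\Omega_\rho\,\rho'(p)=\frac d{hI_\rho}.
\]
Hence $\kappa\ne1$ and $d\neq0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
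\section{The return map - Proof of Theorem \ref{thm:D}}\label{sec:return}

We fix $\beta_0$, and take $\rho_0$ and $p$ as in
Proposition~\ref{pr:regular}. We write $G_\beta$ to display the
dependence on $\beta$, and abbreviate $G=G_{\beta_0}(p)$ and
$G'=G'_{\beta_0}(p)$. All limits and symbols $o(\cdot)$, $O(\cdot)$
refer to $(\eps,\beta,\rho_*)\to(0,\beta_0,\rho_0)$. The letter $C$
denotes constants independent of these parameters, and
$T=\log(1/\eps)$.

We allow complex initial conditions and complex $\rho$. Uniform
estimates then give estimates for all derivatives, by Cauchy's formula.

\subsection{Following a burst}

\begin{lemma}\label{le:burst}
There is a complex polydisc $\cD$ centered at $(-p,\Lambda(-p),\rho_0)$
and, for $(\eps,\beta)$ near $(0,\beta_0)$ with $\eps>0$, a holomorphic
map $(q_0,v_0,\rho)\mapsto(u_1,q_1)$ on $\cD$ with the following
properties. For real arguments, $(u_1,q_1)$ lies on the forward orbit of
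the point $(x,\dot x,q)=(\eps^4,\eps^4v_0,q_0)$ and is reached in time
$O(T)$. Moreover, uniformly on $\cD$,
\begin{enumerate}
\item $q_1-G_\beta(-q_0)$ and its first derivatives are $O(\eps T)$;
\item $C^{-1}\eps^{4.08}\le|u_1|\le C\eps^{3.92}$;
\item if the coordinates $q_0$ of two arguments differ by $O(\eps)$,
then the corresponding values satisfy $|u_1-\tilde u_1|=o(|u_1|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compare the orbit with the burst from $q_0$ of the system with
$\eps=0$ and the same $\beta$.

\emph{First stage: leaving the axis.} Use $v=\dot x/x$ as an unknown,
and the real variable $\xi=\log x$ in place of time:
\[
 \frac{dv}{d\xi}=-v-1-\frac{q+x^2}v,\qquad
 \frac{dq}{d\xi}=\frac{\beta x^2-\eps(q+\rho)}v,\qquad
 \eps^4\le x\le\delta .
\]
Fix a small convex complex neighborhood $\cN$ of
$(v,q)=(\Lambda(-p),-p)$. On $\cN$, for small $\delta$, the
$v$-derivative $-1+(q+x^2)/v^2$ of the first right-hand side has real
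part at most $-1$. Along the burst we have
$(v,q)=(\Lambda(q_0),q_0)+O(x)$, so it stays well inside $\cN$ if
$\delta$ and $\cD$ are small.

Let $D_v,D_q$ be the moduli of the differences between the orbit and the
burst. While the orbit is in $\cN$, their upper derivatives in $\xi$
satisfy
\[
 D_v'\le-D_v+CD_q,\qquad D_q'\le Cx^2D_v+C\eps .
\]
Initially $D_q=O(\eps^4)$, and $D_v$ has a value $D_v^0$ which is small
with $\cD$. If $M$ is the supremum of $D_q$, then
\[
 D_v\le D_v^0\,\eps^4/x+CM,\qquad M\le C\eps^4+C\delta^2M+C\eps T .
\]
For small $\delta$ this gives $M=O(\eps T)$. So the orbit stays in
$\cN$, and at $x=\delta$ it is within $O(\eps T)$ of the burst.

\emph{Second stage: the excursion.} From $x=\delta$ we apply the flow
for a fixed large time, and shrink $\cD$. The two solutions end as close
as we wish to the equilibrium at height $G$, and within $O(\eps T)$ of
each other. Since the axis is invariant, $|u|$ is bounded away from zero
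during this stage.

\emph{Third stage: landing.} We apply the flow for the further time
$8T$, and call the result $(u_1,q_1)$. The transverse linearization at
height $G$ has eigenvalues $-\frac12\pm i\omega_0$. Choose a Hermitian
norm in which its eigenvectors are orthogonal. In a small convex complex
neighborhood $\cU$ of the equilibrium we then have
\begin{align}\label{eq:land}
 -0.51\le\frac d{dt}\log|u|\le-0.49,\qquad|\dot q|\le C|u|^2+C\eps .
\end{align}
So the solutions remain in $\cU$ during this stage, and (2) follows.

Consider two such solutions which start this stage within $O(\eps T)$ of
each other. They may have different values of $\rho$, and one of them
may have $\eps=0$. If $\cU$ is small, the norms $D_u,D_q$ of their
differences satisfy
\[
 \dot D_u\le-0.49D_u+Ce^{-0.49t}D_q,\qquad
 \dot D_q\le Ce^{-0.49t}D_u+C\eps .
\]
With $M(t)=\sup_{[0,t]}D_q$ we obtain
\[
 e^{0.49t}D_u(t)\le C\eps T+CtM(t),\qquad
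 M(t)\le C\eps T+C\int_0^tse^{-0.98s}M(s)\,ds .
\]
By Gronwall's inequality, at time $8T$,
\begin{align}\label{eq:diff}
 D_q=O(\eps T),\qquad D_u=O(\eps^{4.92}T^2).
\end{align}
At this time the height of the burst is $G_\beta(-q_0)+O(\eps^7)$. This
proves (1), the bound on derivatives following from Cauchy's estimates
on a smaller polydisc. Two orbits as in (3) are within $O(\eps T)$ of
each other after the second stage, because their bursts are within
$O(\eps)$. So (3) follows from \eqref{eq:diff} and (2).
\end{proof}

\subsection{The cross-section}

At a height $q>1/4$ we use polar coordinates $(R,\vfi)$ in the
$u$-plane, defined by
\begin{align}\label{eq:polar}
 x=\omega(q)^{-1/2}R\cos\vfi,\qquad
 \dot x+\tfrac12x=\omega(q)^{1/2}R\sin\vfi .
\end{align}
For constant $q$, the equation $\ddot x+\dot x+qx=0$ becomes
$\dot R=-R/2$, $\dot\vfi=-\omega(q)$.

For real $q_0$ near $-p$, apply Lemma~\ref{le:burst} to
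$(q_0,\Lambda(q_0),\rho_*)$, and let $R$ be the radius of $u_1$ at
height $q_1$. By items (1) and (2), the continuous function
\[
 q_0\longmapsto\eps\log\big(\eps^{-4}k(q_0)^{-1/2}R\big)
 +I(q_0,q_1,\rho_*)
\]
converges uniformly to $I(q_0,G_{\beta_0}(-q_0),\rho_0)$. This limit has
a simple zero at $-p$, by \eqref{eq:dI} and $\kappa\neq1$. So we can
choose a zero $q_0^*=-p+o(1)$ of the function above. Let
$(u_1^*,q_1^*)$ be the corresponding point, and $(R_*,\vfi_*)$ its polar
coordinates. Then $q_1^*=G+o(1)$ and
\begin{align}\label{eq:balance}
 R_*=O(\eps^{3.92}),\qquad
 k(q_0^*)^{-1/2}R_*\,e^{I(q_0^*,q_1^*,\rho_*)/\eps}=\eps^4 .
\end{align}

Put $\Theta(q,\rho)=\Omega(q,\rho)/\eps-\pi/4$. We describe the
parameter $\rho$ and the points of the plane $q=q_1^*$ by variables
$(w,z,\gamma)$, where
\begin{align}\label{eq:coord}
 \rho=\rho_*+\eps\gamma,\qquad R=R_*e^{z},\qquad
 \vfi=w+\Theta(q_1^*,\rho).
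\end{align}
For bounded real $(z,\gamma)$ we have $x^2=o(\eps)$, so $\dot q<0$ and
the plane is transverse to the flow.

\subsection{The passage along the axis}

The solution on the axis starting at height $q_1^*$ is
\[
 Q(t)=-\rho+(q_1^*+\rho)e^{-\eps t}.
\]
Let $Q_*$ be this function for $\rho=\rho_*$, and define $t_*$ by
$Q_*(t_*)=q_0^*$. Then
\begin{align}\label{eq:ell}
 \eps t_*\to\ell:=\log\frac{G+\rho_0}{\rho_0-p}>0 .
\end{align}
We need a rough bound valid through the turning point $Q_*=1/4$, and
precise asymptotics at the two ends.

\subsubsection{A bound for the linear equation}

\begin{lemma}\label{le:prop}
Let $W$ be a continuous complex function with $W=Q_*+O(\eps)$ on
$[0,t_*]$. Then each solution of $\ddot x+\dot x+Wx=0$ satisfies
\[
 |u(t)|\le C\eps^{-2/3}\exp\Big(\int_s^t\Lambda(Q_*)\Big)|u(s)|,
 \qquad0\le s\le t\le t_* .
\]
\end{lemma}

\begin{proof}
The function $f=e^{t/2}x$ solves $\ddot f+Vf=0$, where $V=W-\frac14$.
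Put $V_*=Q_*-\frac14$, $n=\max\{|V_*|^{1/2},\eps^{1/3}\}$ and
$E=(|\dot f|^2+n^2|f|^2)^{1/2}$. Then
\[
 \frac{\dot E}E\le\frac{|n^2-V|}{2n}+\frac{\max\{\dot n,0\}}n .
\]
The function $V_*$ is bounded and decreases at a speed comparable to
$\eps$. So the integral of the last term is at most $\frac13T+C$. Where
$|V_*|\ge\eps^{2/3}$, the first term is at most
$\Lambda(Q_*)+\frac12+C\eps|V_*|^{-1/2}$, and
$\int\eps|V_*|^{-1/2}dt\le C$. The remaining times form an interval of
length $O(\eps^{-1/3})$, on which the first term is $O(\eps^{1/3})$.
Hence
\[
 E(t)\le C\eps^{-1/3}\exp\Big(\int_s^t\big(\Lambda(Q_*)+\tfrac12\big)\Big)E(s).
\]
To conclude, note that
$C^{-1}\eps^{1/3}|u|\le e^{-t/2}E\le C|u|$.
\end{proof}

\subsubsection{Bessel functions}

The equation $\ddot f+(Q-\frac14)f=0$ has the exact solutions
\[
 f_1=\sqrt{\pi/\eps}\,J_\nu(\zeta),\quad
 f_2=\sqrt{\pi/\eps}\,Y_\nu(\zeta),\qquad
 \nu=\frac2\eps\sqrt{\rho+\tfrac14},\quad
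 \zeta=\frac2\eps\sqrt{\rho+Q(t)} .
\]
In our notation Debye's formulas \cite[\S\S8.4, 8.41]{Wa} read as
follows. For $Q=q_1^*+O(\eps)$, with $\omega=\omega(Q)$ and
$\Theta=\Theta(Q,\rho)$,
\begin{equation}\label{eq:deb1}
\begin{aligned}
 f_1&=\omega^{-1/2}\cos\Theta+O(\eps),&\qquad
 \dot f_1&=\omega^{1/2}\sin\Theta+O(\eps),\\
 f_2&=\omega^{-1/2}\sin\Theta+O(\eps),&
 \dot f_2&=-\omega^{1/2}\cos\Theta+O(\eps).
\end{aligned}
\end{equation}
For $Q=q_0^*+O(\eps)$, with $k=k(Q)$ and $S=S(Q,\rho)$,
\begin{align}\label{eq:deb2}
 f_2=-k^{-1/2}e^{S/\eps}(1+O(\eps)),\qquad
 \dot f_2=(k+O(\eps))f_2,\qquad |f_1|+|\dot f_1|=O(|e^{-S/\eps}|).
\end{align}
These formulas remain valid when $Q$ and $\rho$ differ from the real
base values by complex amounts $O(\eps)$; see also \cite[\S8.6]{Wa}.
Indeed, they come from the saddle point method applied to the integrals
$\int\exp(\zeta\sinh\tau-\nu\tau)\,d\tau$, with $\zeta/\nu$ away from
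$0$, $1$ and $\infty$. Our perturbation changes $\zeta$ and $\nu$ by
bounded amounts. On the same contours, this multiplies the integrand by
an entire amplitude bounded by $\exp(Ce^{|\operatorname{Re}\tau|})$,
which the decay of the main factor absorbs. The formulas for
$\dot f_1,\dot f_2$ follow from those for $f_1,f_2$ by Cauchy's
estimates on discs of unit radius in $t$.

\subsubsection{The nonlinear passage}

\begin{lemma}\label{le:pass}
Let $(w,z,\gamma,s)$ range in a bounded complex set, and let
$t(s)=t_*+O(1)$ be defined by $Q(t(s))=q_0^*+\eps s$. The solution of
\eqref{eq:sys} with initial condition \eqref{eq:coord} exists along the
path $[0,t_*]\cup[t_*,t(s)]$, and satisfies $|x|\le\eps^3$ there. At
time $t(s)$ it is holomorphic in $(w,z,\gamma,s)$, and
\begin{align*}
 x&=\eps^4\big(e^{z+I_\rho\gamma-s/h}\sin w+o(1)\big),\\
 \dot x&=\Lambda(q_0^*)\,x+O(\eps^5),\qquad
 q=q_0^*+\eps s+O(\eps^5).
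\end{align*}
\end{lemma}

\begin{proof}
Let $\bar u=(\bar x,\dot{\bar x})$ solve
$\ddot{\bar x}+\dot{\bar x}+Q\bar x=0$ with $\bar u(0)=u(0)$, and put
$m(t)=R_*\exp\int_0^t\Lambda(Q_*)$. The function $m$ first decreases and
then increases. By \eqref{eq:balance}, $m(t_*)=O(\eps^4)$, and so
$m=O(\eps^{3.92})$ on $[0,t_*]$.

As long as $|x|\le\eps^3$, the equation for $q$ gives
$|q-Q|+|x|^2=O(\eps^5)$. Also $Q=Q_*+O(\eps)$. So Lemma~\ref{le:prop}
applies with $W=q+x^2$ and yields
$|u|\le C\eps^{-2/3}m=o(\eps^3)$. By continuity these bounds hold on all
of $[0,t_*]$. Variation of constants, with Lemma~\ref{le:prop} for
$W=Q$, now gives
\[
 |u(t_*)-\bar u(t_*)|\le C\eps^{-4/3}\cdot\eps^5\cdot t_*\cdot m(t_*)
 =O(\eps^6).
\]
The segment $[t_*,t(s)]$ has bounded length. So Gronwall's inequality
extends to it the bounds $|u|=o(\eps^3)$, $q-Q=O(\eps^5)$ and
$u-\bar u=O(\eps^6)$.

It remains to compute $\bar u$. Write $e^{t/2}\bar x=A_1f_1+A_2f_2$. The
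angles $\vfi$ and $\Theta(q_1^*,\rho)$ have bounded imaginary parts. By
\eqref{eq:polar}, \eqref{eq:coord} and \eqref{eq:deb1},
\[
 A_1=O(R_*),\qquad
 A_2=R\big(\sin(\Theta(q_1^*,\rho)-\vfi)+O(\eps)\big)
 =-R_*e^z(\sin w+O(\eps)).
\]
By \eqref{eq:I} we have
$S(Q(t),\rho)/\eps-t/2=I(Q(t),q_1^*,\rho)/\eps$. At time $t(s)$ this
equals
\[
 I(q_0^*,q_1^*,\rho_*)/\eps-s/h+I_\rho\gamma+o(1).
\]
Since $S(-p,\rho_0)>0$, the contribution of $f_1$ is exponentially
small. The assertions follow from \eqref{eq:deb2}, \eqref{eq:balance}
and $\Lambda=k-\frac12$.
\end{proof}

\subsection{Composition of the transitions}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $w$ range in a small complex neighborhood of a compact subinterval
of $(0,\pi)$, and $(z,\gamma)$ in a bounded complex set. By
Lemma~\ref{le:pass} and Rouch\'e's theorem, the equation $x=\eps^4$ has
a holomorphic solution
\[
 s=h\,(z+I_\rho\gamma+\log\sin w)+o(1),
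\]
which is real for real data. At the corresponding point,
\[
 q_0=q_0^*+\eps s+O(\eps^5),\qquad v_0=\dot x/x=\Lambda(q_0^*)+O(\eps).
\]
Now $(q_0,v_0,\rho)$ is within $O(\eps)$ of
$(q_0^*,\Lambda(q_0^*),\rho_*)$. Items (1) and (3) of
Lemma~\ref{le:burst} give
\[
 q_1=q_1^*-\eps G's+o(\eps),\qquad u_1=u_1^*+o(R_*).
\]

For bounded complex times from this point we have $|u|=O(R_*)$,
$q+x^2=G+o(1)$ and $\dot q=-\eps(G+\rho_0+o(1))$. So the orbit meets the
plane $q=q_1^*$ at a time, of either sign,
\[
 \tau=-\frac{G's}{G+\rho_0}+o(1)=-\frac{2\kappa s}h+o(1),
\]
which depends holomorphically on the data. It does so with polar
coordinates $R=R_*e^{-\tau/2+o(1)}$ and
$\vfi=\vfi_*-\omega_0\tau+o(1)$. Let $\psi\in[0,2\pi)$ be congruent to
$\vfi_*-\Theta(q_1^*,\rho_*)$ modulo $2\pi$. In the coordinates
\eqref{eq:coord} the new point is
\begin{align*}
 z'&=\kappa\,(z+I_\rho\gamma+\log\sin w)+o(1),\\
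 w'&=\psi-\Omega_\rho\gamma+2\omega_0z'+o(1).
\end{align*}
Since $\kappa\ne0$ and $d\neq0$, we may replace $z$ and $\gamma$ by
\[
 y=\kappa\,(2\omega_0z-w+\psi-\Omega_\rho\gamma),\qquad
 a=(1-\kappa)\psi+d\,\gamma .
\]
By the definition \eqref{eq:const} of $d$, we obtain
\[
 w'=a+\kappa w+2\omega_0\kappa\log\sin w+y+o(1),\qquad y'=o(1).
\]
If $\kappa<0$, we further replace $(w,y,a,d)$ by
$(\pi-w,-y,(1-\kappa)\pi-a,-d)$. In both cases we get \eqref{eq:limit}
with $c=2\omega_0|\kappa|$. The convergence is uniform on a complex
neighborhood of any given box, so it holds with all derivatives. The
return time is $t_*+O(T)$, and \eqref{eq:ell} gives the last assertion
of the theorem.

Finally we check that $F_a$ is an embedding of the real rectangle on
which it is defined. It is a local diffeomorphism, because the flow is
transverse to the section at both ends. For injectivity it suffices to
see that no interior point of one of our orbit arcs lies in the
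rectangle. Points of the rectangle have $q=q_1^*$ and $|u|\le\eps^3$.
During the passage along the axis, $q$ decreases strictly. In the first
stage of the burst $q$ is near $-p$, and in the second stage $|u|$ is
bounded away from zero. From the third stage on, $|u|$ decreases by
\eqref{eq:land}, and once $|u|\le\eps^3$ the height $q$ decreases
strictly. So the arc can meet the rectangle only at its endpoints.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Strange attractors - Proof of Theorems \ref{thm:A} and
\ref{thm:B}}\label{sec:attr}

\subsection{The limit family}

Write $g(w)=\kappa w+c\log\sin w$ and $g_a=a+g$. We do not know the
values of $\kappa$ and $c$. We only use that $g''<0$ and that
$g\to-\infty$ at both ends of $(0,\pi)$. Let $w_c$ be the unique
critical point of $g$.

\begin{lemma}\label{le:cheb}
There are $a_*\in\RR$ and $0<w_-<w_c<w_+<\pi$ such that
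\[
 g_{a_*}(w_c)=w_+,\qquad g_{a_*}(w_+)=g_{a_*}(w_-)=w_-,\qquad
 g'(w_-)>1.
\]
Let $w_-(a)$ be the continuation of the fixed point $w_-$, and put
$\Delta(w,a)=g_a^2(w)-w_-(a)$. At $(w_c,a_*)$ we have
$\Delta=\Delta_w=0$, $\Delta_{ww}>0$ and $\Delta_a<0$.
\end{lemma}

\begin{proof}
For $w\in(0,w_c)$ let $\hat w\in(w_c,\pi)$ satisfy $g(\hat w)=g(w)$. The
continuous function $g(w_c)-g(w)-(\hat w-w)$ tends to $+\infty$ as
$w\to0$. It is negative for $w$ near $w_c$, since $g'(w_c)=0$. Let $w_-$
be a zero of it, and put $w_+=\hat w_-$ and $a_*=w_--g(w_-)$. The three
equalities for $g_{a_*}$ follow.

Set $\lambda=g'(w_-)$. By strict concavity,
\[
 \lambda>\frac{w_+-w_-}{w_c-w_-},\qquad
 -g'(w_+)>\frac{w_+-w_-}{w_+-w_c}.
\]
Thus $\lambda>1$ and $1/\lambda+1/|g'(w_+)|<1$. As
$w_-'(a_*)=-1/(\lambda-1)$, we find
\[
 \Delta_a=1+g'(w_+)+\frac1{\lambda-1}
 =\frac\lambda{\lambda-1}-|g'(w_+)|<0 .
\]
Finally, $\Delta_{ww}=g'(w_+)g''(w_c)>0$.
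\end{proof}

From now on we fix a box in Theorem~\ref{thm:D} which contains
$[w_-,w_+]\times\{0\}\times\{a_*\}$ in its interior. The next lemma is
the classical rescaling at a homoclinic tangency \cite[Chapter 3]{PT}.
Applying it to the limit family makes it uniform in $\eps$.

\begin{lemma}\label{le:renorm}
After affine changes of each of the variables $w,y,a$, depending on $n$,
the iterates $H_a^{n+2}$ converge as $n\to\infty$ to the family
\[
 (\xi,\eta)\mapsto(\xi^2+\eta+\alpha,\,0),
\]
with all derivatives in $(\xi,\eta,\alpha)$, uniformly on compact sets.
\end{lemma}

\begin{proof}
Put $\lambda_a=g'(w_-(a))$. Koenigs' theorem gives an analytic family of
increasing local coordinates $\phi_a$ with $\phi_a(0)=w_-(a)$ and
$g_a(\phi_a(t))=\phi_a(\lambda_at)$. On $(w_-(a),w_c)$ we have $g'>0$,
and $g_a(w)>w$ up to and including $w_c$. So we can extend $\phi_a$ by
the functional equation, and normalize it so that $\phi_a(1)=w_c$ and
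$\phi_a'>0$ on $[0,1]$.

Near $(t,y,a)=(0,0,a_*)$ define
$\chi(t,y,a)=\phi_a^{-1}\big(g_a(g_a(w_c+t)+y)\big)$. Then
$\chi_t(0,y,a)=0$. By Lemma~\ref{le:cheb}, $\chi$ vanishes at
$(0,0,a_*)$, while $\chi_{tt}$, $\chi_y$ and $\chi_a$ do not. Moreover,
\[
 H_a^{n+2}(w_c+t,y)=\big(\phi_a(\lambda_a^n\chi(t,y,a)),\,0\big).
\]
Since $\chi_a\neq0$, the equation $\chi(0,0,a)=\lambda_a^{-n}$ has
solutions $a_n\to a_*$. Let $\delta_n=\lambda_{a_n}^{-n}$, and
substitute
\[
 t=\delta_n\xi,\qquad y=\delta_n^2\eta,\qquad a=a_n+\delta_n^2\alpha .
\]
For bounded complex $(\xi,\eta,\alpha)$ we have
$\lambda_a^n=\delta_n^{-1}(1+O(n\delta_n^2))$. Therefore
\[
 \phi_a(\lambda_a^n\chi)=w_c+\delta_n\,\phi_{a_*}'(1)
 \big(\tfrac12\chi_{tt}\xi^2+\chi_y\eta+\chi_a\alpha+o(1)\big),
\]
with the derivatives of $\chi$ taken at $(0,0,a_*)$. Multiplying
$\xi,\eta,\alpha$ by non-zero constants gives the result. For large $n$
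all the intermediate iterates of real points lie in the interior of the
chosen box.
\end{proof}

\subsection{Physical measures}

We use the following form of the theorems of Benedicks--Carleson
\cite{BC} and Benedicks--Young \cite{BY}, which is contained in the main
theorem of Berger \cite{Be}.

\begin{theorem}\label{thm:berger}
There are $\delta_0,c_0>0$ such that, if $B:\RR^2\times\RR\to\RR^2$ has
$C^2$ norm less than $\delta_0$, then the map
\[
 (\xi,\eta)\mapsto(\xi^2+\eta+\alpha,0)+B(\xi,\eta,\alpha)
\]
has an SRB measure for a set of $\alpha\in[-2,-1]$ of Lebesgue measure
at least $c_0$.
\end{theorem}

For small $\delta_0$, every invariant probability measure of such a map
is supported in $[-3,3]\times[-1,1]$, since other orbits escape to
infinity or enter this rectangle. So, by a cut-off and after reducing
$\delta_0$, it suffices that $B$ be defined and small on $[-4,4]^3$. For
small $\delta_0$ the map also has a hyperbolic attracting fixed point
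for every $\alpha\in[-\frac12,0]$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $(\beta_0,\rho_0)$ be as in Theorem~\ref{thm:D}. Fix $n$ such that
the error in Lemma~\ref{le:renorm} is less than $\delta_0/2$ in the
$C^2$ norm on $[-4,4]^3$. By Theorem~\ref{thm:D}, for all
$(\eps,\beta,\rho_*)$ in a neighborhood of $(0,\beta_0,\rho_0)$ with
$\eps>0$, the family $F_a^{n+2}$ in the same coordinates satisfies the
hypothesis of Theorem~\ref{thm:berger}.

The return time is smooth, positive and bounded. So the suspension of an
SRB measure of $F_a^{n+2}$ is an SRB measure of the flow. It is
physical, because the flow contracts volume. The parameter $\alpha$ is a
fixed affine function of $a$, and $\rho=\rho_*+\eps(a-a_0)/d$ with $a_0$
bounded. Hence there are $C_1,c_1>0$ such that, throughout the
neighborhood, the interval
\[
 [\rho_*-C_1\eps,\ \rho_*+C_1\eps]
\]
contains a set of measure at least $c_1\eps$ of parameters with a
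physical SRB measure. It contains another such set with a stable
periodic orbit. Since $\rho_*$ is arbitrary near $\rho_0$, any fixed
small interval around $\rho_0$ contains a number of disjoint intervals
of this kind comparable to $1/\eps$. So in it both sets of parameters
have measure bounded below by a positive constant, for all
$(\eps,\beta)$ near $(0,\beta_0)$ with $\eps>0$.

We return to the original parameters. By \eqref{eq:param},
\[
 \rho=\rho_H+\Big(\frac r{r_H}-1\Big)
 \Big(\rho_H+\frac{(\beta+\eps)(2-\beta-\eps)}4\Big).
\]
This is an increasing affine function of $r/r_H$ whose coefficients are
continuous in $(\eps,\beta)$. At $(\eps,\beta)=(0,\beta_0)$ it maps $J$
onto an open interval above $\beta_0/(2\beta_0-2)$. We choose $\rho_0$
in that interval, outside the countable exceptional set. This proves the
assertions for $(\eps,\beta)$ in a neighborhood of $(0,\beta_0)$.

Finitely many such neighborhoods cover
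$\{0\}\times[2\sigma_0/(\sigma_0+1),2]$. For small $\eps_0$ they contain
all the pairs $(\eps,\beta)$ allowed by \eqref{eq:regime}. This
completes the proof.
\end{proof}

\subsection{Homoclinic tangencies}

We collect the known results that we need. They concern only a
neighborhood of the closure of the orbit of tangency, so they apply to
embeddings of a rectangle.

\begin{theorem}\label{thm:tang}
Consider a $C^\infty$ one-parameter family of surface diffeomorphisms.
Suppose that, at the parameter $a_1$, a saddle fixed point with
eigenvalues $0<\lambda_s<1<\lambda_u$ and $\lambda_s\lambda_u<1$ has a
quadratic homoclinic tangency which unfolds generically. Then every
neighborhood of $a_1$ contains
\begin{enumerate}
\item other parameters at which the same saddle has a quadratic
homoclinic tangency that unfolds generically \cite[Chapter 3]{PT};
\item an interval in which the parameters with a homoclinic tangency are
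dense, and those with infinitely many sinks are residual
\cite{Ne,Ro83,PT};
\item a set of positive measure of parameters with a strange attractor
\cite{MV} carrying an SRB measure \cite{WY}, provided that at $a_1$ we
have $\lambda_s^i\lambda_u^j\ne1$ for all integers $i,j\geq0$ with
$0<i+j\le n_0$.
\end{enumerate}
Here $n_0$ is the order required by Sternberg's linearization theorem,
and is a locally bounded function of the eigenvalues.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By the covering argument above, it suffices to treat the families $F_a$
of Theorem~\ref{thm:D} close to the limit.

For $a$ near $a_*$, the point $(w_-(a),0)$ is a hyperbolic fixed point
of $H_a$, with eigenvalues $\lambda_a=g'(w_-(a))>1$ and $0$. So $F_a$
has a nearby saddle. Its eigenvalues $\lambda_s,\lambda_u$ are analytic
in $a$, and $\lambda_u\to\lambda_a$. The divergence of \eqref{eq:sys} is
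$-(1+\eps)$, so $\lambda_s\lambda_u=e^{-(1+\eps)t(a)}\in(0,1)$, where
$t(a)$ is the period of the corresponding closed orbit. Consequently
\[
 \eps\,\frac{\log\lambda_s}{\log\lambda_u}\longrightarrow
 -\frac\ell{\log\lambda_a}.
\]
The limit is not constant in $a$, since $g''<0$ and $w_-'(a)\ne0$. Hence
$\log\lambda_s/\log\lambda_u$ is a non-constant analytic function of
$a$, and each resonance occurs only at isolated parameters.

Local invariant manifolds of a hyperbolic fixed point depend
continuously on the family, also for maps that are not invertible. So
the local stable manifold of the saddle is a graph $w=w^s(y,a)$, which
converges in $C^2$ to that of $H_a$. The local unstable manifold
converges to a segment of $y=0$. Under $g_a$, the point $w_c$ has a
backward orbit in $(w_-(a),w_c)$ tending to $w_-(a)$, and $g'>0$ along
it. Applying a fixed iterate of $F_a$, we see that the unstable manifold
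contains a graph $y=y^u(w,a)$ over a neighborhood of $w_c$, with
$y^u\to0$ in $C^2$.

Write $(w'',y'')=F_a^2(w,y^u(w,a))$ and
\[
 \tilde\Delta(w,a)=w''-w^s(y'',a).
\]
The zeros of $\tilde\Delta$ are homoclinic points, and
$\tilde\Delta\to\Delta$ in $C^2$ near $(w_c,a_*)$. By
Lemma~\ref{le:cheb}, the map $(\Delta,\Delta_w)$ vanishes at
$(w_c,a_*)$ with Jacobian $-\Delta_a\Delta_{ww}\neq0$. So
$(\tilde\Delta,\tilde\Delta_w)$ has a nearby zero, at which
$\tilde\Delta_{ww}\ne0$ and $\tilde\Delta_a\neq0$. This is a quadratic
homoclinic tangency that unfolds generically.

By item (1) of Theorem~\ref{thm:tang}, we can move to a nearby tangency
of the same kind at which the finitely many resonances in item (3) do
not occur. Items (2) and (3) now give the two assertions for $F_a$. They
pass to the flow by suspension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The global attractor is upper semicontinuous in $r$, and a dominated
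splitting extends to nearby invariant sets of nearby flows. So its
existence is an open condition on $r$. It thus suffices to exclude it
when a periodic saddle $\Gamma$ has a point $P$ of homoclinic tangency.

Suppose that $E\oplus F$ is a dominated splitting with $\dim E=1$. Over
$\Gamma$, the bundle $E$ is the strong stable direction and $F$ is
tangent to $W^u(\Gamma)$. Directions other than $E_P$ approach $F$ in
forward time. So $E_P$ is the strong stable direction at $P$, which lies
in $T_PW^s(\Gamma)$. Directions outside $F_P$ approach $E$ in backward
time, so $F_P=T_PW^u(\Gamma)$. The tangency gives $E_P\subset F_P$, a
contradiction. The case $\dim E=2$ follows by reversing time. The last
assertion is a consequence of \cite[Theorem 2.13]{AS}.
\end{proof}

\end{document}
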